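\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\def\C{{\mathbb C}}
\def\Z{{\mathbb Z}}
\def\T{{\mathbb T}}
\def\SS{{\mathbb S}}
\def\A{{\cal A}}
\def\M{{\cal M}}
\def\R{{\cal R}}
\def\K{{\cal K}}
\def\V{{\cal V}}
\def\Y{{\cal Y}}
\def\cL{{\cal L}}
\def\cS{{\cal S}}
\def\cO{{\cal O}}
\def\e{\epsilon}
\def\La{\Lambda}
\def\f#1{{\mathfrak #1}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\rk}{rk}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}

\title{Schottky Uniformization of Flat Bundles\\ on Riemann Surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We solve the Schottky uniformization problem for bundles on a compact Riemann surface of genus $g\geq 2$. For any connected complex reductive group, a topologically trivial bundle which has a holomorphic connection has one with trivial monodromy along all the $a$-cycles, and such connections are Zariski dense. No stability or genericity is assumed. In particular, a vector bundle comes from a representation of the Schottky group if and only if its indecomposable summands have degree zero.
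\end{abstract}

\tableofcontents

\section{Introduction}

In \cite{We} Weil determined the holomorphic vector bundles on a compact Riemann surface $X$ which are induced by a representation of the fundamental group. They are those whose indecomposable summands have degree zero. Such a bundle is induced by many representations, and one would like to normalize the choice. The unitary normalization of Narasimhan and Seshadri \cite{NS} applies only to polystable bundles, and it is not holomorphic. For line bundles there is a holomorphic one, which consists in making the $a$-periods trivial. It presents the Jacobian as $(\C^*)^g/\Z^g$ and leads to the Fourier series of the classical theta functions.

In the present paper we show that this second normalization is possible for all flat bundles.

Let $X$ have genus $g\geq2$. Fix canonical generators $a_1,b_1,\dots,a_g,b_g$ of $\pi_1=\pi_1(X,x_0)$, and let $F_g$ be the free group obtained by setting all $a_i=1$. A representation $\pi_1\to G$, or a flat connection, is called {\em Schottky} if it factors through $F_g$. A holomorphic $G$-bundle is Schottky if it has a holomorphic Schottky connection. (This is ``strict Schottky'' in \cite{CFF}.) The {\em Schottky map} sends a point of $\Hom(F_g,G)=G^g$ to the bundle that it induces.

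Florentino \cite{Fl} proved that the Schottky bundles include the flat line bundles, the maximally unstable flat bundles of rank two, the flat vector bundles in genus one, and an open subset of the moduli space of semistable bundles. Florentino, Mour\~ao and Nunes \cite{FMN} used the Schottky map in genus one to describe non-abelian theta functions as class functions on $SL(n,\C)$. They also recorded the conjecture that its image is dense in higher genus. Tyurin \cite{Ty} discusses this problem for a general curve. Florentino and Ludsteck \cite{FL} treated unipotent bundles, and posed as an open problem whether all flat bundles are Schottky. Casimiro, Ferreira and Florentino \cite{CFF} extended the local results to reductive groups and showed that Schottky bundles are topologically trivial. For semistable vector bundles on a $p$-adic Mumford curve, the analogous statement is a theorem of Faltings \cite{Fa1}.

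\begin{theorem}\label{main}
Let $G$ be a connected complex reductive group, and let $X$ have genus $g\geq 2$. A holomorphic $G$-bundle $P$ on $X$ is Schottky if and only if it is topologically trivial and admits a holomorphic connection. In that case the Schottky connections are Zariski dense in the affine space of all holomorphic connections on $P$.
\end{theorem}

Together with \cite{We,NS,Ra}, this gives at once the following.

\begin{corollary}\label{cor}
A vector bundle on $X$, semistable or not, is Schottky if and only if each of its indecomposable summands has degree zero. For every $G$, each point of the moduli space of topologically trivial semistable $G$-bundles is represented by a Schottky bundle.
\end{corollary}

The proof follows four steps.

\begin{itemize}
\item[1)] A Schottky connection extends over a handlebody, so the Chern--Simons functional trivializes the determinant line bundle over the Schottky locus. In proposition \ref{growth} we compute the growth of this trivialization. It is governed by a K\"ahler potential on the Hitchin base.

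\item[2)] By pluripotential theory, we deduce in theorem \ref{lagr} that Schottky connections are Zariski dense in every algebraic Lagrangian subvariety of the de Rham moduli space whose general point has dense monodromy.

\item[3)] This is not enough, because some flat bundles have only reducible connections. For example, let $g=2$ and let $E$ be the non-split extension of $L^{-1}$ by a line bundle $L$ of degree zero with $L^2\not\cong\cO$. Since $E$ is simple, its $SL(2,\C)$-connections form an affine space of dimension $3$. Those which preserve $L$ already have dimension $h^0(K_X)+h^0(L^2K_X)=3$. Proposition \ref{structure} shows that the general connection on any flat bundle is a general extension of a connection for a Levi subgroup, and that the latter moves in a Lagrangian.

\item[4)] Only a half-dimensional space of extension classes is Schottky. Proposition \ref{dense} shows that these spaces become Zariski dense when one twists by the Schottky connections of the trivial line bundle. This is a statement of algebraic independence for twisted periods, which we prove by convolution on the Jacobian.
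\end{itemize}

The paper is organized accordingly. Section \ref{s2} introduces the moduli spaces and carries out the first step, and section \ref{s3} carries out the second. Section \ref{s4}, which is independent of these two, deals with twisted periods. In section \ref{s5} we describe the general connection on a flat bundle and prove theorem \ref{main}.

\section{Flat Bundles and the Determinant Line}\label{s2}

In sections \ref{s2} and \ref{s3}, the group $G$ is semisimple and simply connected. It is embedded in $SL(n,\C)$ with a maximal compact subgroup inside $SU(n)$. The symplectic form on $H^1(X,\f g)$ is the one defined by the trace. We put $d=(g-1)\dim G$ and $dd^c=\frac i\pi\partial\bar\partial$. The letters $C,c$ denote positive constants independent of $\e$.

\subsection{The Hodge Moduli Space}

Every $G$-bundle on $X$ is smoothly trivial. An $\e$-connection is therefore given by $\f g$-valued forms $\alpha$ and $\Phi$, of types $(0,1)$ and $(1,0)$, with
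$$\bar\partial\Phi+[\alpha,\Phi]+\e\,\partial\alpha=0.$$
For $\e=0$ this is a Higgs bundle. For $\e\neq0$ it says that $\A=\alpha+\Phi/\e$ is flat. We use the following known facts.

\begin{itemize}
\item[(H1)] \cite{Si1,Si2,Si3,HZ} Semistable $\e$-connections framed at $x_0$ have a fine moduli space $\R$, with a good quotient $q:\R\to\M$ by $G$. We write $\R_\e,\M_\e$ for the fibres of the function $\e$. The group $\C^*$ acts by rescaling $(\e,\Phi)$, and every orbit in $\M$ has a limit in $\M_0$. Monodromy identifies $\R_\e$ analytically with $\Hom(\pi_1,G)$ for $\e\ne0$. This variety is irreducible of dimension $D=2d+\dim G$ \cite{Li}. Any compact subset of $\M$ is covered by a compact set of points of $\R$ with closed orbits \cite{Ne}.

\item[(H2)] \cite[\S4]{Si1} A positive power of the inverse determinant of cohomology of the rank $n$ bundle descends to a very ample line bundle $\cL$ on $\M$. It is Simpson's polarization for $GL(n,\C)$, pulled back by a quasi-finite map. We give $\cL$ a Fubini--Study metric with curvature form $\omega$, and measure volumes in $\M$ with $\omega$.

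\item[(H3)] \cite{Fa2,Si2,BD,DP} The Hitchin map $h:\M_0\to B\cong\C^d$ is proper, and the fibres of $\R_0\to B$ have dimension at most $d+\dim G$. Over a dense Zariski open set $B^\circ$, the fibres of $h$ are connected and consist of stable Higgs bundles with only central automorphisms. Near these fibres $\M$ is smooth, $q$ is a principal bundle for the adjoint group, and both $\e$ and $h$ are submersions.

\item[(H4)] Locally on $\R$, the universal family is given by a holomorphic map $r\mapsto(\alpha_r,\Phi_r)$. Conversely, the classifying map to $\R$ is locally the restriction of a holomorphic map on an open set of a Sobolev space of triples $(\e,\alpha,\Phi)$. This is Kuranishi's construction: a gauge transformation depending holomorphically on $\alpha$ brings it to a finite-dimensional slice, and there $\Phi$ is determined by its harmonic part.
\end{itemize}

If $\Phi=\varphi\,dz$, with $z=x+iy$, and $\varphi$ has eigenvalues $\lambda_j$, we put
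$$\K(\Phi)=\int_X\sum_j|\lambda_j|^2\,dx\,dy .$$
This is H\"older continuous in $\Phi$, with exponent $1/n$. On Higgs bundles it is a function $\K(b)$ of $b\in B$, which is positive for $b\neq0$.

We take $B^\circ$ inside the locus of smooth cameral covers. Then $\K$ is smooth and strictly plurisubharmonic on $B^\circ$, where it is a potential for the special K\"ahler metric (cf.\ \cite{DP,BH}). Indeed, $\K$ is a multiple of the hermitian intersection form, evaluated on the class of the tautological $1$-form of the cameral cover. This class depends holomorphically on $b$, and its derivative is injective with values in holomorphic forms.

Let $\cS\cong G^g\subset\R_1$ be the Schottky locus, and let $\SS=q(\cS)\cong G^g/\!/G$. They are closed analytic subsets of codimension $d$ in $\R_1$ and $\M_1$, and $\dim\SS=d$. For real $\e>0$, we denote their rescalings by $\cS_\e\subset\R_\e$ and $\SS_\e\subset\M_\e$. Finally, $\SS_0\subset\M_0$ is the set of limits of sequences $x_j\in\SS_{\e_j}$ with $\e_j\to0$.

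\subsection{The Chern--Simons Section}

Let $\sf H$ be the handlebody with $\partial{\sf H}=X$ in which the curves $a_i$ bound discs. Since $G$ is $2$-connected, a flat form $\A$ with Schottky monodromy extends to a flat form on $\sf H$. Put
$$S(\A)=\frac13\int_{\sf H}\tr\A^3+\int_X\tr(\A^{1,0}\wedge\alpha),\qquad \alpha=\A^{0,1}.$$
Changing the extension adds a period of the form $\frac13\tr(u^{-1}du)^3$ on $G$. Such a period is real, so $\im S$ is well defined. For a variation through flat forms we have $\delta(\frac13\tr\A^3)=d\tr(\A\wedge\delta\A)$, and hence
\begin{equation}\label{dS}
\delta S=2\int_X\tr(\A^{1,0}\wedge\delta\alpha).
\end{equation}

By Quillen's theorem \cite{Q}, over the space of all $\alpha$ the bundle $\cL$ has a holomorphic frame $\bf q$ whose Quillen norm satisfies $\log\|{\bf q}\|^2=-2ki\int\tr(\alpha^*\wedge\alpha)$, for a constant $k>0$. The next lemma is the complex form of the identification of $\cL$ with the Chern--Simons line bundle \cite{RSW}.

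\begin{lemma}\label{CS}
On any holomorphic family of flat $G$-bundles over a manifold, $\cL$ has a holomorphic connection, compatible with base change, whose curvature is a multiple of the symplectic form. Over $\cS$ there is a nowhere vanishing invariant holomorphic section $\tau$ of $\cL$ with
$$\log|\tau/{\bf q}(\alpha)|=k\im S(\A).$$
\end{lemma}

\begin{proof}
On the space of all connections $\A$, set
$$\nabla{\bf q}=2ik\int\tr(\A^{1,0}\wedge\delta\alpha)\;{\bf q}.$$
The curvature of $\nabla$ is a multiple of the symplectic form. On the real slice $\A=\alpha-\alpha^*$, it is the Chern connection of the Quillen metric. There it is invariant under unitary gauge transformations. Its moment map is a multiple of the curvature of $\A$, with no additive constant because the gauge algebra is perfect. By analytic continuation, both facts hold for all $\A$ and for the complex gauge group, which is connected. So on families of flat connections $\nabla$ does not depend on the gauge.

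By (\ref{dS}), $e^{-ikS}{\bf q}$ is horizontal along Schottky families. As $G^g$ is simply connected, there is a nonzero horizontal section $\tau$ over $\cS$. It is invariant because the family is constant along each $G$-orbit. The space of Schottky forms $\A$ is connected, so $|\tau/{\bf q}|\,e^{-k\im S}$ is constant on it, and we normalize this constant to $1$.
\end{proof}

The section $\tau$ descends to $\SS$. Since rescaling does not change the underlying bundle, it also gives a section of $\cL$ on each $\SS_\e$.

\subsection{Growth of the Chern--Simons Section}

\begin{proposition}\label{growth}
Let $\A=\alpha+\Phi/\e$, with $0<\e\leq1$, be flat and Schottky, and let $\alpha,\Phi$ be bounded in $C^1$. Then
$$\e^2\im S(\A)=-\K(\Phi)+O(\e^{1/2n}).$$
\end{proposition}

\begin{proof}
We may take $G=SL(n,\C)$. The second term of $S$ is $O(1/\e)$.

Cut $\sf H$ along the $g$ discs. This gives a ball, bounded by the cut surface $X'$ and by discs $D_i^\pm$. On the ball $\A=F^{-1}dF$, and the values of $F$ on $D_i^+$ and $D_i^-$ differ by a constant left factor. We choose the extension so that on each disc the map $F\cdot SU(n)$ to the symmetric space is the geodesic cone over its boundary loop, with vertex on that loop. This is possible because $\pi_1(SU(n))=\pi_2(G)=0$. A Lipschitz extension is sufficient.

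Write $F=Tu$, with $u$ unitary and $T$ upper triangular with positive diagonal. Put $\beta=T^{-1}dT$ and $\vartheta=du\,u^{-1}$, so that $u\A u^{-1}=\beta+\vartheta$. We have $\tr\beta^3=0$, and $\tr\vartheta^3$ is real. Also $d\beta=-\beta^2$ and $d\vartheta=\vartheta^2$. Stokes' theorem therefore gives the Polyakov--Wiegmann formula
\begin{equation}\label{PW}
\im\frac13\int_{\sf H}\tr\A^3=-\int_{X'\cup\bigcup D_i^\pm}\im\tr(\beta\wedge\vartheta).
\end{equation}
Below, the indices $-,0,+$ denote the strictly lower, diagonal and strictly upper parts of a matrix. Let $v$ be a unit highest weight vector in a representation with regular highest weight. The component of $\xi v$ orthogonal to $v$ has norm at least $c|\xi_-|$. Put $s=F^{-1}v$. It is a multiple of $u^{-1}v$, and $ds=-\A s$.

{\em The surface $X'$.} Write $u\Phi u^{-1}=\varphi\,dz$. Up to bounded terms,
$$\e\vartheta=(\varphi_-+\tfrac12\varphi_0)dz-(\varphi_-^*+\tfrac12\varphi_0^*)d\bar z$$
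with an error $O(\e)$, and $\e\beta=\varphi\,dz-\e\vartheta+O(\e)$. It follows that
$$\im\tr(\beta\wedge\vartheta)=\e^{-2}(|\varphi_0|^2+2|\varphi_-|^2)\,dx\,dy+O(1/\e).$$
The section $s$ is holomorphic for $\bar\partial+\alpha$. The Chern connection $d+\alpha-\alpha^*$ has bounded curvature, and its $(1,0)$ derivative of $s$ is $-(\Phi/\e+\alpha^*)s$. The curvature formula for the line spanned by $s$ then gives
$$\Delta\log|s|\geq c\,\e^{-2}|\varphi_-|^2-C.$$
Since $|d\log|s||\leq C/\e$, Green's formula yields $\int_{X'}|\varphi_-|^2=O(\e)$. The eigenvalues of $\varphi$ are within $C|\varphi_-|^{1/n}$ of the entries of $\varphi_0$. Thus the integral over $X'$ in (\ref{PW}) is $\e^{-2}(\K(\Phi)+O(\e^{1/2n}))$.

{\em The discs.} Write $\A=A+\psi$, with $A$ anti-hermitian and $\psi$ hermitian. From $u\psi u^{-1}=\frac12(\beta+\beta^*)$ we obtain
$$i\im\tr(\beta\wedge\vartheta)=\tr(\psi\wedge A)+\tfrac12\tr\big(\beta_+\wedge(\beta_+)^*\big).$$
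The first term cancels between $D_i^+$ and $D_i^-$. For the second, use the polar coordinates $r\in[0,1]$ and $\theta$ of the cone. The boundary loop has speed $O(1/\e)$, so convexity of the distance gives $|\beta(\partial_\theta)|\leq C/\e$.

Along a ray, $F=F_0e^{r\xi}$ modulo $SU(n)$, with $\xi$ hermitian and $|\xi|\leq C/\e$. Hence $|s|=|e^{-r\xi}F_0^{-1}v|$, and
$$|\partial_r\log|s||\leq C/\e,\qquad \partial_r^2\log|s|\geq c\,|\beta_+(\partial_r)|^2 .$$
So $\int_0^1|\beta_+(\partial_r)|^2dr\leq C/\e$. By the Cauchy--Schwarz inequality, the discs contribute $O(\e^{-3/2})$.
\end{proof}

A local frame of $\cL$ on $\M$ differs from ${\bf q}(\alpha_r)$ by a nowhere vanishing holomorphic function of $r$. Moreover, a point of $\SS_\e$ lifts to a point of $\cS_\e$ in the compact set of (H1). Lemma \ref{CS} and proposition \ref{growth} therefore show that
\begin{equation}\label{limit}
-\e^2\log\|\tau(x_\e)\|\longrightarrow k\,\K(h(x))\qquad\hbox{whenever }\ \SS_\e\ni x_\e\to x\in\M_0 .
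\end{equation}

\section{Schottky Connections and Lagrangian Subvarieties}\label{s3}

\subsection{The Volume of the Schottky Locus}

\begin{lemma}\label{lower}
There is a compact set ${\cal C}\subset\M$ with $\vol(\SS_\e\cap{\cal C})\geq c\,\e^{-d}$ for small $\e$.
\end{lemma}

\begin{proof}
Let $\cal C$ be a compact neighbourhood of $h^{-1}(0)$. Put $\phi=-\log\|\tau\|$, so that $dd^c\phi=\omega$ on $\SS_\e$. Embed $G^g/\!/G$ in an affine space by invariant polynomials $t_j$, and put $\ell=1+\log(1+\sum|t_j|^2)$.

Solving the equation for parallel transport shows that $\ell\leq C/\e$ on $\SS_\e\cap{\cal C}$. By (\ref{limit}), $\phi\geq c/\e^2$ on $\SS_\e\cap\partial{\cal C}$. So, for a small constant $c_0$, the set
$$U=\{x\in\SS_\e\cap{\cal C}:\ \phi<c_0\ell/\e\}$$
is relatively compact in the interior of $\cal C$.

Let $\Theta$ be a product of $d-1$ forms, each equal to $\omega$ or to $dd^c\ell$. Let $\chi$ be a smooth convex function vanishing on the negative axis. By Stokes' theorem,
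$$0=\int_U dd^c\chi(c_0\ell/\e-\phi)\wedge\Theta\ \geq\ \int_U\chi'\cdot\big((c_0/\e)\,dd^c\ell-\omega\big)\wedge\Theta .$$
Letting $\chi'$ tend to $1$ on the positive axis, and applying the result $d$ times, we get
$$\int_U\omega^d\geq(c_0/\e)^d\int_U(dd^c\ell)^d .$$

Now fix a small neighbourhood $O$ of the trivial representation in $\SS$. Its underlying bundles are semistable. Hence $\e\cdot O$ tends to $h^{-1}(0)$, and $\phi$ remains bounded on it. So $\e\cdot O\subset U$ for small $\e$, and the last integral is bounded below.
\end{proof}

\begin{lemma}\label{upper}
For every compact set ${\cal C}\subset\M$ we have $\vol(\SS_\e\cap{\cal C})=O(\e^{-d})$. If $h(\SS_0)$ is not Zariski dense in $B$, then this volume is $o(\e^{-d})$.
\end{lemma}

\begin{proof}
Over a general point of $\SS_\e\cap{\cal C}$ there lies a closed orbit of dimension $\dim G$, which meets a fixed compact subset of $\R$. By Lelong's inequality, this orbit has volume at least $c$ in a fixed compact neighbourhood of that subset. By Fubini's theorem, it is therefore enough to prove both bounds for $\cS_\e$, near each point of $\R_0$. Embed a neighbourhood of such a point in a ball with euclidean form $\omega_0$, small enough for (H4) to apply.

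The monodromy $\rho$ of a point of $\R_\e$ in this ball satisfies $|\rho|\leq e^{C/\e}$. We also need a bound in the opposite direction. Let $\omega_{FS}$ be the Fubini--Study form of the affine variety $\Hom(\pi_1,G)$. Then
\begin{equation}\label{lip}
\omega_0\leq e^{C/\e}\,\omega_{FS}
\end{equation}
on any complex submanifold of $\R_\e$ in the ball. To see this, take a tangent vector with monodromy variation $\dot\rho$. Use a fixed partition of unity and parallel transport to convert the cocycle $\dot\rho\rho^{-1}$ into a variation $\dot\A$. It represents the same framed deformation, and its Sobolev norm is at most $e^{C/\e}|\dot\rho|$. The classifying map of (H4) has bounded derivative, which proves (\ref{lip}).

Choose a chain of irreducible algebraic varieties
$$\Hom(\pi_1,G)=Y_0\supset Y_1\supset\dots\supset Y_d=G^g,\qquad\dim Y_j=D-j,$$
and regard them as analytic subsets of $\R_\e$. Let $f_j$ be a polynomial vanishing on $Y_j$ but not on $Y_{j-1}$. Let $\theta$ be a smooth plurisubharmonic function on the ball, with $-1\leq\theta\leq0$. We claim that, for concentric balls $B'\Subset B''$,
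\begin{equation}\label{step}
\int_{Y_j\cap B'}|\theta|\,\omega_0^{D-j}\leq\frac C\e\int_{Y_{j-1}\cap B''}|\theta|\,\omega_0^{D-j+1}+C_\theta ,
\end{equation}
where $C$ does not depend on $\theta$.

Put $\Theta=[Y_{j-1}]\wedge\omega_0^{D-j}$, and let $\chi$ be a cutoff function for $B'$ in $B''$. By the Poincar\'e--Lelong formula, the left side of (\ref{step}) is at most $\int\chi|\theta|\,dd^c\log|f_j|\wedge\Theta$. Write
$$\log|f_j|=\psi-\log^+(\delta/|f_j|),\qquad\psi=\max(\log|f_j|,\log\delta),\qquad\delta=e^{-C_1/\e}.$$
Since $|\psi|\leq C/\e$, the Chern--Levine--Nirenberg inequality with weight $\theta$ (see \cite[III.3]{De}) bounds the contribution of $\psi$ by the first term on the right of (\ref{step}). In the other contribution we move $dd^c$ onto $\chi\theta$ and use (\ref{lip}). It is then at most
$$C_\theta\,e^{C/\e}\,\delta^\kappa\int_{Y_{j-1}}|f_j|^{-\kappa}\,\omega_{FS}^{D-j+1},$$
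with $C$ independent of $C_1$. The integral is finite for some $\kappa>0$, by resolution of singularities of the projective closure of $Y_{j-1}$. Taking $C_1$ large proves (\ref{step}).

Applying (\ref{step}) $d$ times, with a chain of balls from $B'$ to $B''$, gives
\begin{equation}\label{iter}
\e^d\int_{\cS_\e\cap B'}|\theta|\,\omega_0^{D-d}\leq C\int_{\R_\e\cap B''}|\theta|\,\omega_0^D+C_\theta\,\e .
\end{equation}
As $\e\to0$, the cycles $\R_\e$ converge to a $D$-dimensional cycle supported on $\R_0$. The choice $\theta=-1$ thus gives the first statement.

Suppose that a nonzero polynomial on $B$ vanishes on $h(\SS_0)$. Extend its pull-back to a holomorphic function $\sigma$ on the ball, scaled so that $|\sigma|\leq\frac12$. For $t\geq1$, take $\theta=t^{-1}\log(|\sigma|^2+e^{-t})$. For fixed $t$ and small $\e$ we have $|\theta|\geq\frac12$ on $\cS_\e\cap B'$. By (H3), the zero set of $\sigma$ in $\R_0$ has dimension less than $D$, and $\theta\to0$ outside it as $t\to\infty$. So the right side of (\ref{iter}) tends to zero if we let first $\e\to0$ and then $t\to\infty$.
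\end{proof}

Comparing the two lemmas, we obtain

\begin{corollary}\label{spread}
The set $h(\SS_0)$ is Zariski dense in $B$.
\end{corollary}

\subsection{A Local Intersection Lemma}

\begin{lemma}\label{local}
Let $\mathbb B$ be the unit ball of $\C^d$, and let $K$ be a smooth strictly plurisubharmonic function on $\mathbb B$. For $\e$ in a sequence tending to $0$, let $Z_\e\subset\mathbb B\times\mathbb B$ be an analytic set of pure dimension $d$ and volume $O(\e^{-N})$. Suppose that $Z_\e$ carries a nowhere vanishing holomorphic function $\tau_\e$ with
$$\e^2\log|\tau_\e(b,w)|=-K(b)+O(\e^\kappa),\qquad0<\kappa<1 .$$
Suppose also that there are points $(b_\e,w_\e)\in Z_\e$ with $b_\e\to0$ and $|w_\e|\leq\frac12$. Then, for small $\e$, there are points $(b'_\e,0)\in Z_\e$ with $b'_\e\to0$.
\end{lemma}

\begin{proof}
We restrict $b$ to a small fixed ball about $0$. For $p$ near $0$, Taylor's formula gives a holomorphic quadratic polynomial $P_p$ such that $K-{\rm Re}\,P_p$ vanishes at $p$ and is at least $c|b-p|^2$. Put
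$$z_p=\tau_\e\,e^{P_p/\e^2},\qquad u_p=\e^2\log|z_p|,\qquad\eta=C\e^\kappa .$$
Then $u_p$ is pluriharmonic on $Z_\e$, and $u_p\leq\eta-c|b-p|^2$. At the points with $b=p$ we have $u_p\geq-\eta$.

{\em Approaching $w=0$.} Let $(p,w_1)\in Z_\e$ with $0<|w_1|<1$. By the maximum principle, the fibres of $w$ are discrete on $\{u_p>-5\eta\}$. So $w$ is locally a branched covering on this set. It follows that
$$V(w)=\max\big(\{-4\eta\}\cup\{u_p(b,w):(b,w)\in Z_\e\}\big)$$
is plurisubharmonic on $\mathbb B$. Its maximum on $\{|w|\leq e^{-t}\}$ is a convex function of $t>0$. This function is at most $\eta$, and it is at least $-\eta$ at $t=-\log|w_1|$. Hence it is at least $-3\eta$ at $t=-2\log|w_1|$. We have found a point $(p',w')\in Z_\e$ with
$$|w'|\leq|w_1|^2,\qquad|p'-p|\leq C\sqrt\eta .$$
Start from $(b_\e,w_\e)$ and repeat this $O(\log(1/\e))$ times. The total displacement in $b$ tends to zero. We reach a point $x=(p,w_1)\in Z_\e$ with $p\to0$ and $|w_1|\leq\exp(-\e^{-N-5})$.

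{\em Reaching $w=0$.} Put $\zeta=z_p(x)/(4z_p)$. On the set $\{|\zeta|<1\}$ we have $u_p>-2\eta$, and so $|b-p|\leq C\sqrt\eta$. Thus $(w,\zeta)$ maps this set properly, and with finite fibres, onto a hypersurface $Y$ of $\mathbb B\times\{|\zeta|<1\}$. The hypersurface $Y$ contains $(w_1,\frac14)$, and it avoids $\{|\zeta|<e^{-1/\e^2}\}$.

The function $\log(1+|\zeta|^2)$ is plurisubharmonic on $Z_\e$ and is $O(\e^{-2})$. By the Chern--Levine--Nirenberg inequality, the volume of $Y\cap\{|w|<\frac34\}$ is therefore at most $A=C\e^{-N-2}$. Solve $dd^c\log|f|=[Y]$ with the standard $L^1$ estimate. This gives a holomorphic function $f$ on $\{|w|<\frac23,\ |\zeta|<\frac34\}$, with zero set $Y$ and $\|\log|f|\|_{L^1}\leq CA$. In particular, $\log|f|\leq CA$ on $\{|w|\leq\frac12,\ |\zeta|\leq\frac23\}$.

The mean of $\log|f|$ over the sphere of radius $r$ about the origin is a convex function of $\log r$. It is $O(A)$ for $r=\frac14$ and $r=\frac12$, and it is constant for $r<e^{-1/\e^2}$. Hence $\log|f(0,0)|\geq-CA\e^{-2}$.

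Suppose that $f(0,\cdot)$ has no zero in $\{|\zeta|<\frac23\}$. Harnack's inequality then gives $|f(0,\frac14)|\geq\exp(-C\e^{-N-4})$. On the other hand, $f(w_1,\frac14)=0$, so Schwarz's lemma gives $|f(0,\frac14)|\leq2|w_1|e^{CA}$. This is a contradiction for small $\e$. Hence $Y$ meets $\{w=0\}$, and the lemma follows.
\end{proof}

\subsection{Density in Lagrangian Subvarieties}

\begin{definition}
A {\em full Lagrangian} is a closed irreducible algebraic subvariety $\La\subset\M_1$ of dimension $d$, whose very general point has Zariski dense monodromy in $G$, and on which the symplectic form vanishes.
\end{definition}

Let $\Y$ be the normalization of the closure of $\C^*\cdot\La$ in $\M$, and let $\Y_0$ be its fibre over $\e=0$. By (H1), $\Y_0$ is not empty.

\begin{lemma}\label{dominant}
For a full Lagrangian, the proper map $\Y_0\to B$ is surjective.
\end{lemma}

\begin{proof}
Let $\tilde\La\to\La$ be a resolution of singularities. By lemma \ref{CS}, $\cL$ has a flat holomorphic connection on a dense Zariski open subset of $\tilde\La$. This connection extends to $\tilde\La$. Indeed, $q$ is a good quotient, so near a general point of a divisor the map $\tilde\La\to\M_1$ lifts to $\R_1$ after a ramified covering. The connection form becomes holomorphic on this covering, so it has no pole along the divisor. Therefore $c_1(\cL)=0$ in $H^2(\tilde\La,\mathbb Q)$.

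Take a smooth projective compactification of $\tilde\La$, with divisorial boundary, to which $\cL$ extends as a big line bundle. The class of this extension is a combination of boundary components. Hence the boundary divisor is big. So there are $d$ algebraically independent regular functions on $\tilde\La$, and therefore on the normalization of $\La$.

Consider the graded ring $A=H^0(\Y,\cO)$, in which $\e$ has degree one. After multiplication by a power of $\e$, the above functions give homogeneous elements of $A$. Hence $\dim A_m\geq c\,m^d$ for large $m$.

Let $e$ be the dimension of the image of $\Y_0$ in $B$. By properness, $H^0(\Y_0,\cO)$ is a finitely generated graded $\C[B]$-module, with support of dimension $e$. It contains $A/\e A$. No nonzero element of $A$ is divisible by every power of $\e$, so $A_m=0$ for $m\ll0$. Summing the dimensions of the quotients $A_j/\e A_{j-1}$ for $j\leq m$, we find $\dim A_m=O(m^e)$. Thus $e=d$.
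\end{proof}

\begin{theorem}\label{lagr}
The Schottky points are Zariski dense in every full Lagrangian $\La$.
\end{theorem}

\begin{proof}
Let $\La'$ be a proper closed subset of $\La$. The closure of $\C^*\cdot\La'$ meets $\M_0$ in dimension less than $d$. By corollary \ref{spread} and lemma \ref{dominant}, we can choose $b_0\in h(\SS_0)\cap B^\circ$ with the following two properties.
\begin{itemize}
\item[(i)] The fibre $F=h^{-1}(b_0)$ does not meet the closure of $\C^*\cdot\La'$.
\item[(ii)] There is a point $y_0\in\Y_0$ over $b_0$ at which $\Y$ is smooth and $(\Y_0)_{\rm red}\to B$ is \'etale.
\end{itemize}
Near any point of $F$, take coordinates $(\e,b,w)$ on $\M$ such that $b=h-b_0$ on $\M_0$. Take also a local section of $q$ and a frame $s$ of $\cL$. By lemmas \ref{CS} and \ref{upper} and proposition \ref{growth}, the sets $\SS_\e$ and the functions $\tau/s$ satisfy the hypotheses of lemma \ref{local} in this chart, with $K=k\K$.

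Fix a sequence $\e_j\to0$ along which points of $\SS_{\e_j}$ converge to a point of $F$. Let $F'$ be the set of all points of $F$ which are limits along this sequence. It is closed and not empty. It is also open, by lemma \ref{local} applied after translations in $w$. Since $F$ is connected, $F'=F$.

Near $y_0$ we have $\e=t^m$, where $(t,b)$ are coordinates on $\Y$. So, near the image of $y_0$ in $F$, the variety $\e\cdot\La$ contains a graph $w=w_t(b)$, with $t=\e^{1/m}$ and $w_t(b)$ holomorphic in $(t,b)$. Apply lemma \ref{local} in the coordinates $(b,w-w_t(b))$. We obtain points of $\SS_{\e_j}\cap\e_j\cdot\La$ which converge to a point of $F$. By (i), they lie outside $\e_j\cdot\La'$ for large $j$.
\end{proof}

\section{Twisted Periods and the Jacobian}\label{s4}

\subsection{Convolution of Local Systems}

Let $J$ be the Jacobian of $X$, and let $i:X\to J$ be an Abel map. We recall the following from \cite{KW,Sc} and \cite[\S1]{Kr}.

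A perverse sheaf on $J$ is {\em negligible} if its Euler characteristic is zero. Modulo negligible objects, perverse sheaves form a Tannakian category under convolution. Its one-dimensional objects are the skyscraper sheaves $\delta_a$. After a twist by a general local system of rank one, the cohomology of a given perverse sheaf is concentrated in degree zero. In the de Rham moduli space of rank one connections, this holds outside a proper algebraic subset. The cohomology in degree zero then gives a fibre functor.

Direct image by an isogeny does not change the identity component of the Tannaka group. A simple object which is not invariant under any nonzero translation remains irreducible for that identity component.

Suppose that $X$ is hyperelliptic, with involution $\iota$, and let $V$ be an irreducible local system. A nondegenerate pairing $V\otimes\iota^*V\to\C$, if there is one, is unique up to a scalar. It is then either symmetric or skew on the fibres over the fixed points of $\iota$.

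\begin{definition}
A local system $V$ on $X$ is {\em admissible} if it is irreducible and, in case $X$ is hyperelliptic, it has no such skew pairing.
\end{definition}

Local systems of rank one are admissible, and tensoring by them preserves admissibility. Let $V_\nu$ be admissible local systems, indexed by a finite set of positive integers $\nu$. Put
$$\V_\nu=([\nu]\circ i)_*V_\nu[1],$$
where $[\nu]$ is multiplication by $\nu$ on $J$. The proof of the next lemma uses Larsen's alternative and the Goursat--Kolchin--Ribet argument; see \cite{Ka1,Ka2}. The case of a constant sheaf was treated by Weissauer \cite{Wei}.

\begin{lemma}\label{big}
For all $r_\nu\geq0$, the convolution product of the objects $\Sym^{r_\nu}\V_\nu$ is simple in the Tannakian category.
\end{lemma}

\begin{proof}
First consider $\V=i_*V[1]$, with $V$ admissible. It is simple, of dimension $(2g-2)\rk V\geq2$, so its Tannaka group is reductive. The curve $i(X)$ has trivial stabilizer in $J$. Hence $\V$ is irreducible for the identity component, whose derived Lie algebra $\f d$ is therefore nonzero.

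The direct image of $(V\boxtimes V)[2]$ on the symmetric square $X^{(2)}$ splits into two summands. Each is the intermediate extension of a local system which pulls back to $V\boxtimes V$ off the diagonal, so each is simple. Their direct images on $J$ are $\Sym^2\V$ and $\bigwedge^2\V$. The map $X^{(2)}\to J$ is an embedding, except that in the hyperelliptic case it contracts one curve to a point $a$. So each of these two objects has at most one constituent other than $\delta_a$. By Schur's lemma, $\delta_a$ occurs in $\V*\V$ if and only if $V\cong\iota^*V^*$, and then it occurs once.

If $\delta_a$ does not occur, then $\V*\V$ has two irreducible constituents. So does $\V*\V^\vee$, since the endomorphism algebras of the two objects have the same dimension. Thus $\f{sl}(\V)$ is an irreducible module, and $\f d=\f{sl}(\V)$.

If $\delta_a$ occurs, the pairing of $V$ with $\iota^*V$ is symmetric, by admissibility. Since $\iota$ preserves the orientation, the induced form on $H^1$ is skew. So the group acts by symplectic similitudes, and $\Sym^2\V$ is irreducible. Then $\f{sp}(\V)$ is an irreducible module, and $\f d=\f{sp}(\V)$.

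By invariance under isogenies, each $\V_\nu$ has derived Lie algebra $\f d_\nu$ equal to $\f{sl}(\V_\nu)$ or $\f{sp}(\V_\nu)$. Suppose that the derived Lie algebra for $\bigoplus\V_\nu$ were smaller than $\bigoplus\f d_\nu$. By Goursat's lemma, some $\V_\nu$ would be isomorphic to another $\V_{\nu'}$, or to its dual, up to a one-dimensional object. The curves $\nu\,i(X)$ and $\pm\nu'\,i(X)$ would then be translates of each other. But $[\nu]$ is birational on $i(X)$, because the stabilizer is trivial. So these curves have the distinct homology classes $\nu^2[X]$ and $\nu'^2[X]$.

The derived Lie algebra is therefore $\bigoplus\f d_\nu$. The lemma follows, since the symmetric powers of the standard representations of $\f{sl}$ and $\f{sp}$ are irreducible.
\end{proof}

\subsection{Density of Schottky Extension Classes}

Let $u=(u_1,\dots,u_g)$ be linear coordinates on $J$ such that the $a$-periods form the lattice $\Z^g$. Then $\T=\C^g/\Z^g\cong(\C^*)^g$ covers $J$, with deck group $\Pi\cong\Z^g$. For $m\in\C^g$, let $\chi_m$ be the local system defined by the connection $d+2\pi i\,m\cdot du$.

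For $m\in\Z^g$, the local system $\chi_m$ is a character of $\Pi$, so it is Schottky on $X$. Let $p$ be a nonzero polynomial on $\C^g$ and let $p'$ be a nonzero element of $\C[\Pi]$. Then $p(m)p'(\chi_m)$ does not vanish identically on $\Z^g$. Indeed, it is an exponential polynomial with distinct characters, since the period matrix has positive definite imaginary part. We say that a property holds for {\em almost all} $m\in\Z^g$ if it holds wherever some such product is nonzero.

Let $\cal F$ be a regular holonomic ${\cal D}_J$-module, and let ${\cal P}=R{\cal H}om_{\cal D}({\cal F},\cO^{an})[g]$ be its perverse sheaf of solutions. We will use the two dual spaces
\begin{equation}\label{two}
H^0(J,DR({\cal F}\otimes\chi_{-m}))\qquad\hbox{and}\qquad H^0(J,{\cal P}\otimes\chi_m).
\end{equation}

The family of de Rham complexes is obtained by specializing $R\Gamma(J,{\cal F})$ over the ring $\C[\partial]$ of invariant differential operators. Its cohomology modules are finitely generated. So, outside a proper algebraic subset of $\C^g$, the first space in (\ref{two}) is the fibre at $m$ of the module $H^0(J,{\cal F})$.

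In the same way, the cohomology of ${\cal P}$ twisted by a character of $\Pi$ is obtained by specializing $R\Gamma_c(\T,{\cal P})$ over $\C[\Pi]$. So, for almost all $m\in\Z^g$, the second space is the fibre at $\chi_m$ of the finitely generated module $H^0_c(\T,{\cal P})$.

Thus the first family is algebraic in $m$, and the second is algebraic in $\chi_m$. Both algebraic structures are functorial and compatible with the K\"unneth isomorphism for convolution.

\begin{lemma}\label{period}
Let $\cal F$ be simple, and let $\xi\in H^0(J,{\cal F})$ and $\gamma\in H^0_c(\T,{\cal P})$ be non-torsion elements. Then their pairing $\langle\xi,\gamma\rangle_m$ in (\ref{two}) cannot vanish for almost all $m\in\Z^g$.
\end{lemma}

\begin{proof}
The class $\gamma$ belongs to ${\rm Ext}^g_{{\cal D},c}({\cal F},\cO)$ on $\T$. Any analytic section $\xi'$ of $\cal F$ on $\T$ defines a map ${\cal D}\to{\cal F}$, and hence a class $\xi'\cdot\gamma\in H^g_c(\T,\cO)$. The map $\xi'\mapsto\xi'\cdot\gamma$ commutes with holomorphic differential operators on $\T$.

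Since $\T$ is Stein, Serre duality identifies $H^g_c(\T,\cO)$ with the continuous dual of $\cO(\T)\,du$. Computing the pairing (\ref{two}) on the covering $\T$ gives, for $\xi'\in H^0(J,{\cal F})$,
$$\langle\xi',\gamma\rangle_m=(\xi'\cdot\gamma)\big(e^{-2\pi i\,m\cdot u}du\big).$$

Suppose that $\langle\xi,\gamma\rangle_m=0$ for almost all $m$. After multiplying $\xi$ and $\gamma$ by nonzero elements of $\C[\partial]$ and $\C[\Pi]$, the right side vanishes for $\xi'=\xi$ and for every $m\in\Z^g$. Laurent polynomials are dense in $\cO(\T)$, so $\xi\cdot\gamma=0$.

As $\cal F$ is simple, it is generated by $\xi$. Any $\xi'\in H^0(J,{\cal F})$ therefore lies in the coherent subsheaf obtained by applying operators of some bounded order to $\xi$. By Cartan's theorem B, $\xi'=P\xi$ on $\T$ for a holomorphic differential operator $P$. Hence $\xi'\cdot\gamma=0$. Since the pairing (\ref{two}) is perfect, $\gamma$ has zero fibre at almost all $\chi_m$. So $\gamma$ is torsion, a contradiction.
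\end{proof}

The spaces $\bigoplus_\nu H^1_{dR}(X,V_\nu\otimes\chi_m^\nu)$ form an algebraic vector bundle $\cal H$ over a dense Zariski open subset of $\C^g$. Its points can be read as extension classes. We now deduce algebraic independence from the irreducibility of symmetric powers, in analogy with the theory of Siegel normality \cite{BBH}.

\begin{proposition}\label{dense}
Let the $V_\nu$ be admissible and Schottky. Then the union of the subspaces
$$\bigoplus_\nu H^1(F_g,V_\nu\otimes\chi_m^\nu)\subset{\cal H}_m,\qquad m\in\Z^g,$$
is Zariski dense in $\cal H$.
\end{proposition}

\begin{proof}
Otherwise there is a nonzero polynomial function on the fibres of $\cal H$, rational in $m$, which vanishes on these subspaces. Each subspace is a direct sum over $\nu$. So we may take the function to be homogeneous, of some degree $r_\nu$, on each summand.

We have $H^1(X,V_\nu\otimes\chi_m^\nu)=H^0(J,\V_\nu\otimes\chi_m)$. Let $\cal P$ be the unique non-negligible simple constituent of the convolution product in lemma \ref{big}, and let $\cal F$ be the corresponding $\cal D$-module. By the K\"unneth formula and generic vanishing, our function is a nonzero rational section of the first family in (\ref{two}). Clearing denominators, we get a non-torsion element $\xi\in H^0(J,{\cal F})$.

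For a general character $\chi$ of $\Pi$, the subspace $H^1(F_g,V_\nu\otimes\chi^\nu)$ has dimension $(g-1)\rk V_\nu>0$, and it varies algebraically with $\chi$. Let $\gamma_\nu$ be a nonzero rational section of this subbundle. Then $\bigotimes\gamma_\nu^{r_\nu}$ is a nonzero rational section of the second family in (\ref{two}). It gives a non-torsion element $\gamma\in H^0_c(\T,{\cal P})$. By construction $\langle\xi,\gamma\rangle_m=0$ for almost all $m$, which contradicts lemma \ref{period}.
\end{proof}

\subsection{The Hyperelliptic Case}

We must check that the skew pairings excluded above do not arise in our application.

\begin{lemma}\label{skew}
Let $G$ be semisimple and simply connected, let $\La$ be a full Lagrangian, and let $V$ be an irreducible representation of $G$. Then the associated local system $V_y$ is admissible for all $y$ in a dense Zariski open subset of $\La$.
\end{lemma}

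\begin{proof}
Admissibility is a Zariski open condition, and $V_y$ is irreducible for very general $y$. So we may suppose that $X$ is hyperelliptic and that $V_y$ has a skew pairing for all general $y\in\La$. In particular $\dim V>1$.

Take $y$ very general, and let $\f h$ be the sum of the simple ideals of $\f g$ which act nontrivially on $V$. Then $\f h_y\subset{\rm End}\,V_y$ is the bundle of Lie algebras of the monodromy group. The pairing therefore lifts $\iota$ to an involution $\jmath$ of $\f h_y$, given by $\xi\mapsto-\xi^\dagger$.

The pairing persists along $\La$. So the projection of $T_y\La$ to $H^1(X,\f h_y)$ is fixed by $\jmath$. Being a projection of a Lagrangian subspace, it is coisotropic. On the other hand, the fixed subspace of $\jmath$ is symplectic. To see this, replace the trace form on $\f h$ by its average under $\jmath$. The average is again a positive combination of Killing forms, and it gives the same form on the fixed subspace. A symplectic subspace containing a coisotropic one is the whole space. Hence $\jmath$ acts trivially on $H^1(X,\f h_y)$.

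The Lefschetz formula, summed over the $2g+2$ fixed points $x$ of $\iota$, now reads
$$(2g-2)\dim\f h=-\sum_x\tr\jmath_x .$$
Any involution of $\f h$ has trace at least $-\rk\f h$, with equality only if it acts by $-1$ on a Cartan subalgebra. Since $\dim\f h\geq3\rk\f h$ and $3(2g-2)\geq2g+2$, equality must hold at each $x$. So a Cartan subalgebra acts on the fibre of $V_y$ at $x$ by self-adjoint operators. Distinct weight spaces are then orthogonal, and the pairing is nonzero on the highest weight line. It cannot be skew.
\end{proof}

\section{Schottky Uniformization}\label{s5}

\subsection{The Structure of a General Connection}

Let $G$ again be semisimple and simply connected. For an algebraic subgroup $H\subset G$, let $\R(H)\subset\R_1$ be the closed algebraic subvariety of framed connections with monodromy in $H$. If $Q=MN$ is a parabolic subgroup with its Levi decomposition, there is a projection $p:\R(Q)\to\R(M)$. We call the image of a connection under $p$ its {\em Levi part}.

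Let $P$ be a $G$-bundle whose affine space $\bf A$ of holomorphic connections is not empty.

\begin{proposition}\label{structure}
There are a parabolic subgroup $Q=MN$, possibly equal to $G$, a dense Zariski open set ${\bf A}^\circ\subset{\bf A}$ and a morphism $\sigma:{\bf A}^\circ\to\R(Q)$, such that $\sigma(\nabla)$ is isomorphic to $(P,\nabla)$ as a flat $G$-bundle. For very general $\nabla$, they have the following properties.
\begin{itemize}
\item[a)] The Levi part of $\sigma(\nabla)$ has Zariski dense monodromy in $M$.
\item[b)] The image $I\subset H^1(X,\f q)$ of $d\sigma$ is the full preimage of a Lagrangian subspace of $H^1(X,\f m)$.
\end{itemize}
\end{proposition}

\begin{proof}
Let $\Gamma$ be the Zariski closure of the monodromy of $\nabla$, and let $\f u$ be the Lie algebra of its unipotent radical. Choose a shortest rational cocharacter $\lambda$ whose grading $\f g=\bigoplus_{j\in\mathbb Q}\f g_j$ satisfies $\f u\subset\f g_{\geq1}$. If $\f u=0$, then $\lambda=0$.

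By Kempf's theorem \cite{Ke}, the parabolic subgroup $Q$ with Lie algebra $\f g_{\geq0}$ depends only on $\f u$. It therefore contains $\Gamma$. We may choose $\lambda$ so that $M$, with $\f m=\f g_0$, contains a Levi factor $R$ of $\Gamma$. Then $R$ is the algebraic monodromy group of the Levi part.

Let $\bar u$ denote the component of $u\in\f u$ in $\f g_1$. The cocharacter $\lambda$ is also optimal for these components \cite[Prop.\ 1.9]{RR}, so their centralizer lies in $\f q$. In other words,
\begin{equation}\label{ness}
\xi\in\f g_j,\quad j<0,\quad[\bar u,\xi]=0\ \hbox{ for all }u\in\f u\qquad\Longrightarrow\qquad\xi=0 .
\end{equation}

{\em The reduction in a family.} Reductive subgroups fall into countably many conjugacy classes. Choose a countable algebraically closed field $k_0\subset\C$ over which our data, and representatives of these classes, are defined. Take $\nabla$ generic over $k_0$. The group $\Gamma$ is the Tannaka group of the algebraic connection, so the construction of $Q$ commutes with ${\rm Aut}(\C/k_0)$. The flat reduction to $Q$ is thus defined over $k_0(\nabla)$. It spreads out to a morphism $\sigma$, which gives the above reduction at every generic point.

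The condition that the Levi part has monodromy in a conjugate of $R$ is constructible, and it is defined over $k_0$. By generic smoothness, the Levi parts near $\nabla$ are conjugate to a holomorphic family of $R$-connections. Hence
\begin{equation}\label{inR}
p_*I\subset H^1(\f r)\subset H^1(\f m).
\end{equation}
Here and below, cohomology is that of local systems on $X$.

{\em A Lagrangian subspace.} The image $F$ of $T_\nabla{\bf A}=H^0(X,{\rm ad}\,P\otimes K_X)$ in $H^1(\f g)$ is Lagrangian, by Serre duality. It is also the image of $I$. Let $I'\subset H^1(\f q)$ be the preimage of $F$. Then $I'$ is the sum of $I$ and the image of $H^0(\f g/\f q)$. Hence
$$p_*I'=p_*I+{\rm im}\,\delta,\qquad\delta:H^0(\f g/\f q)\to H^1(\f m),$$
where $\delta$ is the connecting map.

The symplectic forms of $H^1(\f g)$ and $H^1(\f m)$ have the same pull-back to $H^1(\f q)$. So $p_*I'$ is isotropic. For the same reason, any $a\in H^1(\f q)$ with $p_*a\perp p_*I'$ belongs to $I'$. In particular $\ker p_*\subset I'$. The map $\delta$ is the transpose of the connecting map $H^1(\f m)\to H^2(\f n)$, so $({\rm im}\,\delta)^\perp={\rm im}\,p_*$. It follows that $p_*I'$ is Lagrangian.

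{\em The rank of $\delta$.} Let $\f s=\f g^R$. It is a graded reductive Lie algebra. Put $\f s'=\f s_0\cap[\f s,\f s]$. Represent an element of $H^0(\f g/\f q)$ by an $R$-invariant vector $\xi\in\f g_{<0}$, so that $[\f u,\xi]\subset\f q$. Applying (\ref{ness}) to the lowest component of $\xi$ shows that $\xi\in\f s_{\geq-1}$.

For $\exp(u)r\in\Gamma$ we then have
$${\rm Ad}(\exp(u)r)\,\xi-\xi\equiv[\bar u,\xi_{-1}]\pmod{\f n}.$$
So $\delta\xi$ depends only on $\xi_{-1}$. The connected group with Lie algebra $\f s'$ has an open orbit in $\f s_{-1}$ \cite{Vi}. Therefore
$$\rk\delta\leq\dim\f s_{-1}\leq\dim\f s' .$$

{\em Conclusion.} Write $\f m=\f r\oplus\f r^\perp$. The projection of the Lagrangian $p_*I'$ to $H^1(\f r^\perp)$ is coisotropic. By (\ref{inR}), its dimension is at most $\rk\delta$. Also $\f s'\subset(\f r^\perp)^R$, since $\f r$ commutes with $\f s$. We obtain
$$\dim\f s'\geq\rk\delta\geq\tfrac12h^1(\f r^\perp)=(g-1)\dim\f r^\perp+h^0(\f r^\perp)\geq(g-1)\dim\f r^\perp+\dim\f s' .$$
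As $g\geq2$, this forces $\f r=\f m$, which proves a). Then $\f s$ is the centre of $\f m$. So $H^0(\f g/\f q)=0$ and $I=I'$, which proves b).
\end{proof}

\subsection{Proof of the Main Theorem}

\begin{proof}[Proof of theorem \ref{main}]
A Schottky bundle has a holomorphic connection. It is topologically trivial because it extends over a handlebody, which retracts onto a graph.

Conversely, let $P$ be topologically trivial with ${\bf A}\neq\emptyset$. Then $P$ lifts to a topologically trivial bundle for a finite covering of $G$ which is the product of a torus and a simply connected semisimple group. The lift has the same connections. For a torus, the Schottky connections form a translate of the lattice spanned by the normalized differentials, and this is Zariski dense. So we may assume that $G$ is semisimple and simply connected.

Suppose that the Schottky connections are not Zariski dense. We can then shrink ${\bf A}^\circ$, in proposition \ref{structure}, so that it contains none of them. The constructible set ${\cal W}=Q\cdot\sigma({\bf A}^\circ)\subset\R(Q)$ contains no Schottky point. Let ${\cal B}\subset\R(M)$ be the closure of $p({\cal W})$.

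{\em Schottky points in $\cal B$.} Let $Z$ be the connected centre of $M$. The derived group $M'$ is simply connected. The map $\R(Z)\times\R(M')\to\R(M)$ is a finite \'etale covering, since every homomorphism $\pi_1\to M/M'$ lifts to $Z$. Let $\tilde{\cal B}$ be an irreducible component of the preimage of $\cal B$.

The Levi parts define a morphism from ${\bf A}^\circ$ to the abelian variety of $(M/M')$-bundles of degree zero. This morphism is constant, because ${\bf A}^\circ$ is rational. So the underlying $Z$-bundle is constant on $\tilde{\cal B}$. Let ${\bf A}_Z$ be its space of connections.

By proposition \ref{structure} b), a general tangent space of $\tilde{\cal B}$ gives a Lagrangian subspace of $H^1(\f z)\oplus H^1(\f m')$. It is contained in $(H^0(K_X)\otimes\f z)\oplus H^1(\f m')$, and so it contains $H^0(K_X)\otimes\f z$. Therefore
$$\tilde{\cal B}={\bf A}_Z\times{\cal B}',$$
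where ${\cal B}'$ is closed and $M'$-invariant. By proposition \ref{structure} a), the image of ${\cal B}'$ in the moduli space for $M'$ is a full Lagrangian. Theorem \ref{lagr} and the case of a torus now show that the Schottky points are Zariski dense in $\cal B$. We also see that $\cal B$ is stable under adding elements of $H^0(K_X)\otimes\f z$ to the connection.

{\em Linearization.} As an $M$-module, $\f n$ is a sum of irreducible modules with distinct nontrivial $Z$-weights \cite{Ko}. Choose a cocharacter $\mu$ of $Z$ which acts on these modules with distinct positive weights $\nu$, and write $\f n=\bigoplus\f n_\nu$.

By lemma \ref{skew}, there is a smooth dense open set ${\cal B}^\circ\subset{\cal B}$ on which all the local systems $(\f n_\nu)_y$ are admissible and nontrivial. On this set $H^0(\f n_y)=H^2(\f n_y)=0$. Filtering $N$ by the weights $\nu$, we see that ${\cal E}=p^{-1}({\cal B}^\circ)$ is, analytically, an iterated affine bundle over ${\cal B}^\circ$. It is thus smooth and irreducible. By proposition \ref{structure} b), $\cal W$ is dense in it. So the Schottky points of $\cal E$ lie in a proper closed algebraic subset.

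The split connections form a section ${\cal B}^\circ\subset{\cal E}$. Its normal bundle $\cal N$ has as fibres the spaces of cocycles $Z^1(\pi_1,\f n_y)$. It maps algebraically onto the bundle with fibres $H^1_{dR}(X,\f n_y)$, and the kernel consists of the coboundaries.

Take a nonzero function which is regular near the generic point of this section and vanishes at all Schottky points. Let $f$ be its term of lowest order in the normal direction. After shrinking ${\cal B}^\circ$, this is a homogeneous polynomial function on $\cal N$ which is nonzero on every fibre.

Let $y\in{\cal B}^\circ$ be Schottky. The Schottky points of $p^{-1}(y)$ form a submanifold, isomorphic to $N^g$, which passes through the split connection. Its tangent space there is $Z^1(F_g,\f n_y)$. Hence
\begin{equation}\label{vanish}
f=0\ \hbox{ on }Z^1(F_g,\f n_y),\qquad\hbox{for every Schottky point }y\in{\cal B}^\circ .
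\end{equation}

{\em Twisting.} Fix one Schottky point $y\in{\cal B}^\circ$, and put $V_\nu=(\f n_\nu)_y$. For $m\in\C^g$, let $y(m)\in{\cal B}$ be obtained by adding $2\pi i\,(m\cdot du)\otimes\mu$ to the connection $y$. Then
$$\f n_{y(m)}=\bigoplus_\nu V_\nu\otimes\chi_m^\nu ,$$
and $y(m)$ is Schottky for all $m\in\Z^g$. The space $Z^1(F_g,\f n_{y(m)})$ is the full preimage of $H^1(F_g,\f n_{y(m)})$ in $\cal N$. By proposition \ref{dense}, these spaces are Zariski dense in the restriction of $\cal N$ to the points $y(m)\in{\cal B}^\circ$. So (\ref{vanish}) implies that $f$ vanishes on this restriction, and in particular on the fibre over $y(0)=y$. This contradicts the choice of $f$.
\end{proof}

\section{General Comments and Conclusions}

Theorem \ref{main} holds for every choice of canonical generators, that is, for every handlebody bounded by $X$. In \cite{CFF} the $a$-cycles are also allowed to have central monodromy, and the resulting bundles are shown to be topologically trivial. For $g\geq2$, theorem \ref{main} shows that this gives no additional bundles.

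The hypothesis $g\geq2$ cannot be removed for the notion of Schottky bundle used here. On an elliptic curve, consider the flat $SL(2,\C)$-bundle with monodromy $-1$ along $a$ and $\exp\xi$ along $b$, where $\xi\neq0$ is nilpotent. Its holomorphic connections differ by multiples of $\xi\,dz$. Their monodromy along $a$ is therefore $-\exp(t\xi)$, which is never the identity. For vector bundles, the first statement of corollary \ref{cor} does hold in genus one \cite{Fl}.

The problem arose from the search for an analytic theory of non-abelian theta functions \cite{FMN}. Dividing a section of $\cL^m$ by $\tau^m$ turns it into a holomorphic function on $G^g$ which is invariant under conjugation. Corollary \ref{cor} shows that this description reaches every point of the moduli space of semistable bundles, in every genus $g\geq2$. We have not determined the Fourier expansions of these functions. Our existence proof is also not effective: it gives no bound for the size of the smallest Schottky representation which induces a given bundle.

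\end{document}
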